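\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\def\R{{\mathbb R}}
\def\S{{\mathbb S}}
\def\T{{\mathbb T}}
\def\cA{{\mathcal A}}
\def\cE{{\mathcal E}}
\def\cG{{\mathcal G}}
\def\cL{{\mathcal L}}
\def\cN{{\mathcal N}}
\def\fa{{\mathfrak a}}
\newcommand{\jb}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\parskip=6pt
\parindent=0pt

\title[Sharp pointwise tails without cutoff]{On Gaussian and sharp exponential pointwise estimates for the non-cutoff Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
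We prove that the non-cutoff Boltzmann equation propagates pointwise bounds of the form $Ce^{-\alpha\jb v^p}$, uniformly in time, for every $p\in(0,2]$ and every order $\nu\in(0,2)$ of the angular singularity. For $p<2$ the rate $\alpha$ is preserved. Hard potentials generate such a bound of order $\rho=\min\{2,2\gamma/(2-\nu)\}$. In the space inhomogeneous case the estimates are conditional on hydrodynamic bounds, and they answer a question of Imbert, Mouhot and Silvestre. In the homogeneous case with hard potentials in dimension three they hold for every weak solution. There, when $\rho<2$, we also compute the exact rate of the tail at all times, which shows that $\rho$ is optimal.
\end{abstract}

\maketitle

\section{Introduction}

The Boltzmann equation
\begin{equation}\label{be}
\partial_tf+v\cdot\nabla_xf=Q(f,f),\qquad x\in\T^d,\ v\in\R^d,\ d\ge2,
\end{equation}
describes the density $f(t,x,v)$ of a dilute gas. It is called space homogeneous when $f$ does not depend on $x$. Collisions enter through the operator
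\[
Q(f,h)(v)=\int_{\R^d}\int_{\S^{d-1}}\big(f(v_*')h(v')-f(v_*)h(v)\big)\,|u|^\gamma\,b(\theta)\,d\sigma\,dv_*,
\]
where $u=v-v_*$, $\cos\theta=\sigma\cdot u/|u|$, and
\[
v'=\frac{v+v_*}2+\frac{|u|}2\sigma,\qquad v_*'=\frac{v+v_*}2-\frac{|u|}2\sigma .
\]
The potential is hard if $\gamma>0$ and soft if $\gamma<0$. We work in the non-cutoff case, in which $b(\theta)$ is comparable to $\theta^{-(d-1)-\nu}$ for some $\nu\in(0,2)$.

The subject of this paper is the decay of $f$ for large $|v|$. Since the equilibria are Gaussian, the natural weights are $e^{\alpha\jb v^p}$, where $\jb v=(1+|v|^2)^{1/2}$ and $0<p\le2$. We call $p$ the order and $\alpha$ the rate.

For the homogeneous equation with hard potentials, the $L^1$ theory of these weights began with Bobylev \cite{bo97}. It was extended to the non-cutoff case in \cite{lumo,tagp} and by Fournier \cite{fo}. In dimension three, Fournier proved that moments of every order $p\le2$ propagate, with a loss in the rate, and that a moment of order
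\begin{equation}\label{rho}
\rho=\min\Big\{2,\frac{2\gamma}{2-\nu}\Big\}
\end{equation}
is generated. He also gave a heuristic argument that $\rho$ cannot be improved.

Pointwise bounds go back to Carleman \cite{ca} and Arkeryd \cite{ar}. Under a cutoff assumption, Gamba, Panferov and Villani \cite{gpv} proved that Gaussian upper bounds propagate; see also \cite{agt}. Without cutoff, Gamba, Pavlovi\'c and Taskovi\'c \cite{gpt} obtained the propagation of exponential upper bounds for $\nu\le1$ and $p<4/(\nu+2)$, with a loss in the rate. Their theorem is conditional. It assumes that the weighted supremum is finite, attained and continuous at all times, and they leave open whether such solutions exist.

For the inhomogeneous equation, Silvestre \cite{si} derived an $L^\infty$ bound from bounds on the mass, energy and entropy densities. In the same setting Imbert, Mouhot and Silvestre \cite{ims} obtained polynomial decay for $0\le\gamma+\nu\le2$, and Cameron and Snelson \cite{cs} treated $\gamma+\nu>2$. The later pointwise estimates \cite{hst,il,ghs} are also polynomial. Exponential weights have been handled near equilibrium, for instance in \cite{chj}. The first open question listed in \cite{ims} asks for the generation of exponential upper bounds or the propagation of Gaussian ones, as is known for the Landau equation \cite{css}.

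We prove both statements (Theorem \ref{thm1}). For $p<2$ we show in addition that no rate is lost. We then remove the assumption of \cite{gpt} on the weighted supremum, together with the restrictions on $\nu$ and $p$ (Theorem \ref{thm2}). Finally, we find the exact evolution of the tail of order $\rho<2$ (Theorem \ref{thm3}), which confirms Fournier's prediction.

We use the contact point method of \cite{si,ims}. The new ingredient is a family of barriers
\[
g_R(v)=NR^{-d-1}\,(R/\jb v)^{q}\,e^{-(\jb v/R)^p}
\]
that a solution cannot cross once $R$ is large. For $\jb v\le R$ the barrier is so high that the nonlinear mechanism of \cite{si} applies. For $\jb v\ge R$ it has so little mass that the gas acts like a point mass at the origin, and grazing collisions with that mass slow fast particles down. The resulting dissipation is a pointwise counterpart of the improved Povzner inequality of \cite{fo}. No exponential moment is needed for the a priori estimates.

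{\bf Organization of the paper:} Section \ref{sec2} contains the assumptions, the notions of solution and the known results on moments. The main results are stated in Section \ref{sec3}. Section \ref{sec4} collects tools from earlier work on $L^\infty$ bounds, two of which are proved in the Appendix. Theorems \ref{thm1}, \ref{thm2} and \ref{thm3} are proved in Sections \ref{sec5}, \ref{sec6} and \ref{sec7}.

\section{The Boltzmann equation and its moments}\label{sec2}

\subsection{The Boltzmann equation}
Replacing $b(\theta)$ by $(b(\theta)+b(\pi-\theta))1_{\theta\le\pi/2}$ does not change $Q(f,f)$. We therefore assume throughout that $-d<\gamma\le2$, $0<\nu<2$, and
\begin{equation}\label{b}
b=0\ \text{ on }(\tfrac\pi2,\pi],\qquad 0<b_1\le\theta^{d-1+\nu}b(\theta)\le b_2\ \text{ on }(0,\tfrac\pi2].
\end{equation}
This covers the kernels of \cite{gpt,ims}. Where stated, we also assume that
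\begin{equation}\label{b0}
\theta^{d-1+\nu}b(\theta)\to b_0\quad\text{as }\theta\to0 .
\end{equation}
For a repulsive force $r^{-s}$ in dimension three, both conditions hold with $\gamma=\frac{s-5}{s-1}$ and $\nu=\frac2{s-1}$. If $s>5$, then $\rho=\frac{s-5}{s-2}$.

A function $f\ge0$ of $v$ satisfies the \emph{hydrodynamic bounds} if
\begin{equation}\tag{H}\label{H}
0<m_0\le\int f\,dv\le M_0,\qquad\int f|v|^2dv\le E_0,\qquad\int f\log f\,dv\le H_0 .
\end{equation}
In the very soft case $\gamma<-\nu$, and only there, we include in \eqref{H} the condition
\begin{equation}\label{K0}
(f*|\cdot|^\gamma)(v)\le K_0\jb v^\gamma\quad\text{for all }v.
\end{equation}
It holds, for example, if $f\le C\jb v^{-d}$. A constant is \emph{structural} if it depends only on $d,\gamma,\nu,b_1,b_2$ and the constants in \eqref{H}.

\subsection{Classical and weak solutions}
\begin{definition}
A \emph{classical solution} on an interval $I$ is a continuous $f\ge0$ on $I\times\T^d\times\R^d$ that is $C^1$ in $(t,x)$, is $C^2$ in $v$, and satisfies \eqref{be} at every point. We also require that $\jb v^jf$ be bounded on compact subintervals of $I$, for every $j$.
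\end{definition}
This is essentially the class used in \cite{ims}. None of our constants depends on the bounds for $\jb v^jf$.

\begin{definition}[\cite{vi,amuxy,gpt}]
Let $\gamma>0$, and let $f_0\ge0$ have positive finite mass, finite energy and finite entropy. A \emph{weak solution} of the homogeneous equation is a function $f\ge0$ in $C([0,\infty);\mathcal D')\cap L^1_{\rm loc}([0,\infty);L^1(\jb v^{2+\gamma}dv))$ with $f(0)=f_0$ that solves the equation in the sense of distributions, conserves mass, momentum and energy, and satisfies $\int f(t)\log f(t)\le\int f_0\log f_0$ for all $t$.
\end{definition}

\subsection{Polynomial and exponential moments}
The following known results are used only in Sections \ref{sec6} and \ref{sec7}. The first is a weak form of the main theorem of \cite{tagp}; for $d=3$ see also \cite[Theorem 2]{fo}.

\begin{theorem}[\cite{tagp}]\label{mom}
Let $0<\gamma\le1$ and let $f$ be a weak solution. Then $\sup_{t\ge t_1}\int f(t)\jb v^jdv<\infty$ for all $j$ and all $t_1>0$. If $\int f_0e^{\alpha\jb v^p}dv<\infty$ for some $\alpha,p>0$, the same holds with $t_1=0$.
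\end{theorem}

Together with \cite[Theorem 1.2]{amuxy}, this gives smoothness at positive times.

\begin{theorem}[\cite{amuxy}]\label{smooth}
Let $d=3$ and $0<\gamma\le1$, and assume \eqref{b0}. Then every weak solution satisfies
\begin{equation}\tag{S}\label{S}
f\in L^\infty([t_1,t_2];\mathcal S(\R^d))\quad\text{for all }0<t_1<t_2<\infty .
\end{equation}
\end{theorem}

\section{The main results}\label{sec3}

\begin{theorem}[Propagation and generation of $L^\infty$ tails]\label{thm1}
Let $T\in(0,\infty]$, and let $f$ be a classical solution on $(0,T)$ that satisfies \eqref{H} for all $(t,x)$. In {\rm(a)} and {\rm(b)} assume also that $f$ is a classical solution on $[0,T)$ and that
\begin{equation}\label{data}
f(0,x,v)\le C_0\,e^{-\alpha\jb v^p}\quad\text{for some }C_0,\alpha>0 .
\end{equation}
\begin{itemize}
\item[(a)] If $0<p<2$, then $f(t,x,v)\le Ce^{-\alpha\jb v^p}$, with the same $\alpha$.
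\item[(b)] If $p=2$, then $f(t,x,v)\le Ce^{-\alpha'\jb v^2}$ for some $\alpha'>0$.
\item[(c)] If $\gamma>0$, then with $\rho$ as in \eqref{rho} and $\tau=\min\{t,1\}$,
\[
f(t,x,v)\le C\,\tau^{-d/\nu}\exp\big(-c\,\tau^{\rho/\gamma}\jb v^\rho\big).
\]
\end{itemize}
The constants in {\rm(c)} are structural. Those in {\rm(a)} and {\rm(b)} depend in addition on $C_0,\alpha,p$. None depends on $T$.
\end{theorem}

\begin{theorem}[Weak solutions]\label{thm2}
Let $0<\gamma\le1$ and let $f$ be a weak solution satisfying \eqref{S}. Then the bound {\rm(c)} holds for all $t>0$. If $f_0\le C_0e^{-\alpha\jb v^p}$ almost everywhere, the bound {\rm(a)} or {\rm(b)} holds for all $t>0$. In particular, if $d=3$ and \eqref{b0} holds, these statements are true for every weak solution.
\end{theorem}

To state the last result, let
\[
\fa(t)=\sup\Big\{a\ge0:\int f(t,v)\,e^{a|v|^\rho}dv<\infty\Big\}\in[0,\infty].
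\]

\begin{theorem}[Exact rate of the tail]\label{thm3}
Let $f$ be a weak solution of mass $m$ satisfying \eqref{S}, with $0<\gamma\le1$. Assume \eqref{b0} and $\gamma+\nu<2$, so that $\rho<2$. Then for every $t>0$,
\begin{equation}\label{law}
\fa(t)^{1-\nu/2}=\fa(0)^{1-\nu/2}+\Big(1-\frac\nu2\Big)\kappa t,
\end{equation}
where
\[
\kappa=m\,b_0\,|\S^{d-2}|\,\frac{\Gamma(1-\nu/2)}\nu\Big(\frac\rho8\Big)^{\nu/2}.
\]
The pointwise rate is the same:
\begin{equation}\label{same}
\limsup_{|v|\to\infty}\frac{\log f(t,v)}{|v|^\rho}=-\fa(t).
\end{equation}
\end{theorem}

\begin{remark}
We comment on the sharpness and the scope of these results.
\begin{itemize}
\item[(1)] If $\fa(0)=0$, as for data with a power tail, then $\fa(t)=((1-\nu/2)\kappa t)^{\rho/\gamma}$. So for $\gamma+\nu<2$ neither the order $\rho$ nor the power $\tau^{\rho/\gamma}$ in (c) can be improved, even in $L^1$. For $\gamma+\nu\ge2$ the order $\rho=2$ is optimal because Gaussians are solutions.
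\item[(2)] The loss of rate in (b) is unavoidable. Bounded data with compact support satisfy \eqref{data} for every $\alpha$, while the solution converges to a Gaussian (see e.g.\ \cite{tr}). We do not determine the best $\alpha'$.
\item[(3)] Theorem \ref{thm2} also applies to the Mittag-Leffler weights of \cite{gpt}, which are comparable to exponentials. These two families are the examples given there of an axiomatic class of weights, which we do not consider. Our hypothesis \eqref{S} is hypothesis (i) of \cite{gpt}. It remains an assumption outside the setting of Theorem \ref{smooth}.
\item[(4)] For $d=3$ and on compact subintervals of $(0,\infty)$, homogeneous pointwise bounds with a smaller, unspecified rate already follow by interpolating between \cite{fo} and \cite{amuxy}. That argument gives no pointwise bound up to $t=0$, does not preserve the rate, and does not apply to the inhomogeneous equation.
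\item[(5)] Theorem \ref{thm1} is an a priori estimate. Whether \eqref{H} persists for large inhomogeneous data is not addressed here.
\end{itemize}
\end{remark}

\section{Previous results on $L^\infty$ bounds}\label{sec4}

\subsection{Carleman representation}
For $w\ne v$ let
\[
D(v,w)=\{z\in\R^d:\ z\perp v-w,\ |z|\le|v-w|\}.
\]
Integrals over subsets of hyperplanes are $(d-1)$-dimensional. The next formula combines the cancellation lemma \cite{advw} with Carleman's variables $w=v_*'$, $z=v'-v$; see \cite{si} and \cite[Section 2.1]{ims}.

\begin{lemma}\label{carl}
We have $Q(f,h)=\cL_fh+c_b\,(f*|\cdot|^\gamma)\,h$, where
\begin{align*}
\cL_fh(v)&=\int_{\R^d}f(w)\,|v-w|^{\gamma+\nu}\,I_wh(v)\,dw,\\
I_wh(v)&=\int_{D(v,w)}\Big(\frac{h(v+z)+h(v-z)}2-h(v)\Big)\,k\Big(\frac{|z|}{|v-w|}\Big)\frac{dz}{|z|^{d-1+\nu}},\\
k(s)&=2^{d-1}s^{d-1+\nu}(1+s^2)^{(\gamma-d+2)/2}\,b(2\arctan s),
\end{align*}
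and $c_b=\int_{\S^{d-1}}(\cos^{-d-\gamma}(\theta/2)-1)\,b\,d\sigma\in(0,\infty)$.
\end{lemma}

By \eqref{b}, $k$ lies between positive structural constants on $(0,1]$. Under \eqref{b0}, $k(0+)=2^{-\nu}b_0$. The identity
\begin{equation}\label{fub}
\int_{\R^d}\int_{z\perp y}F(y,z)\,dz\,dy=\int_{\R^d}\int_{y\perp z}F(y,z)\frac{|y|}{|z|}\,dy\,dz
\end{equation}
shows that, if $h\ge0$ and $h(v)=0$, then $\cL_fh(v)=\int h(v+z)K_f(v,z)\,dz$ with
\begin{equation}\label{Kf}
K_f(v,z)=|z|^{-d-\nu}\int_{y\perp z,\ |y|\ge|z|}f(v+y)\,|y|^{1+\gamma+\nu}\,k(|z|/|y|)\,dy .
\end{equation}

\subsection{Consequences of the hydrodynamic bounds}
The first lemma is a version of Silvestre's nonlinear coercivity estimate \cite[Lemmas 7.1 and 7.2]{si}. The second is a standard bound for
\[
\cN(v)=\jb v^{-\gamma}(f*|\cdot|^\gamma)(v).
\]
We write $B_v$ for the ball with center $v$ and radius $\jb v/2$. On it, $\jb v/2\le\jb w\le3\jb v/2$.

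\begin{lemma}\label{coer}
There are structural constants $c_1,C_1,X_1>0$ with the following property. Let $f$ satisfy \eqref{H}, let $\mu>0$, and suppose that $X:=\mu\jb v^{d+1}\ge X_1$. Then $r:=C_1X^{-1/d}\jb v\le\jb v/2$, and
\[
\int_{\{|z|\le r,\ f(v+z)\le\mu/2\}}K_f(v,z)\,dz\ge c_1\jb v^\gamma X^{\nu/d}.
\]
\end{lemma}

\begin{lemma}\label{conv}
Let $f$ satisfy \eqref{H}. If $\gamma\ge0$ or $\gamma<-\nu$, then $\cN\le C$. For all $\gamma$, if $f\le Y\jb v^{-d}$ on $B_v$ with $Y\ge1$, then $\cN(v)\le\varepsilon Y^{\nu/d}+C_\varepsilon$ for every $\varepsilon>0$. Here $C$ is structural, and so is $C_\varepsilon$ for fixed $\varepsilon$.
\end{lemma}

\section{Proof of Theorem \ref{thm1}}\label{sec5}

Unless stated otherwise, $c$ and $C$ denote positive structural constants.

\subsection{Setting up the contradiction argument}
We say that $g$ \emph{touches} $f$ at $v$ if $f\le g$ on $\R^d$ and $f(v)=g(v)$.

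\begin{lemma}\label{contact}
Let $f$ be a classical solution on $[t_1,t_2]$. Let $g(t,v)$ be continuous and $C^1$ in $t$, with $\inf\jb v^jg>0$ for some $j$. Suppose that $f<g$ at $t=t_1$, and that $Q(f,f)<\partial_tg$ at every $(t,x,v)$ such that $g(t,\cdot)$ touches $f(t,x,\cdot)$ at $v$. Then $f<g$ on $[t_1,t_2]$.
\end{lemma}
\begin{proof}
We have $f<g$ for large $|v|$, uniformly in $(t,x)$. If the claim fails, there is thus a first time of contact. At a contact point at that time, $\nabla_xf=0$ and $Q(f,f)=\partial_tf\ge\partial_tg$, a contradiction.
\end{proof}

The lemma requires polynomial tails, so we approximate the exponential by $e_n(y)=(1+y/n)^n$. For $y,y_1,y_2\ge0$,
\[
e_n(y)\uparrow e^y\quad\text{as }n\to\infty,\qquad e_n(y_1+y_2)\le e_n(y_1)\,e_n(y_2).
\]
A \emph{barrier} is a function
\begin{equation}\label{bar}
g(v)=\frac{A}{\jb v^{q}\,e_n(\alpha\jb v^p)},\qquad A,\alpha>0,\quad q\ge0,\quad0<p\le2,\quad n\ge1 .
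\end{equation}
Write $g=e^{-\phi(E)}$ with $E=\jb v^2$, and set
\begin{equation}\label{Lam}
\Lambda=E\phi'(E)=\frac q2+\frac p2\,\frac{\alpha\jb v^p}{1+\alpha\jb v^p/n},\qquad\ell=\phi'(E)=\frac\Lambda{\jb v^2}.
\end{equation}
The function $\phi$ is concave, and $|\nabla\log g|\le2\Lambda/\jb v$. Since $\Lambda$ increases with $E$, $\phi$ is convex in $\log E$. Hence
\begin{equation}\label{tan}
g(y)\le g(v)\big(\jb v/\jb y\big)^{2\Lambda(v)}\quad\text{for all }v,y\in\R^d .
\end{equation}

The strict inequality $\lambda<1$ in the next lemma is the reason why no rate is lost.

\begin{lemma}\label{geom}
Let $z\in D(v,w)$ and $v'=v+z$. Then
\begin{equation}\label{g1}
|v|\le2|v'|+|w|/\sqrt2 .
\end{equation}
For $0<p\le2$ there is $\lambda=\lambda(p)\in(0,1]$, with $\lambda<1$ if $p<2$, such that $\jb v^p\le\jb{v'}^p+\lambda|w|^p$. Consequently
\begin{equation}\label{g2}
e_n(\alpha\jb v^p)\le e_n(\alpha\jb{v'}^p)\;e_n(\lambda\alpha|w|^p).
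\end{equation}
\end{lemma}
\begin{proof}
We have $|v'-w|^2=|v-w|^2+|z|^2\ge2|z|^2$. So $|v|\le|v'|+(|v'|+|w|)/\sqrt2$, which gives \eqref{g1}.

If $|v'|\le|w|/20$, then \eqref{g1} yields $\jb v^p-\jb{v'}^p\le|v|^p\le(0.81)^p|w|^p$. Suppose instead that $|v'|>|w|/20$. Since $v\cdot z=w\cdot z$, we have $|v'|^2=|v|^2+|w+z|^2-|w|^2$, so $\jb v^2\le\jb{v'}^2+|w|^2$. The function $E\mapsto(E+|w|^2)^{p/2}-E^{p/2}$ is nonincreasing. Therefore
\[
\jb v^p-\jb{v'}^p\le\big((1+\tfrac1{400})^{p/2}-(\tfrac1{400})^{p/2}\big)|w|^p .
\]
The last coefficient is $1$ for $p=2$ and less than $1$ for $p<2$.
\end{proof}

\subsection{Splitting of the collision operator}
Let $f=f(v)$ be $C^2$ and rapidly decaying, and let it satisfy \eqref{H}. Suppose that a barrier $g$ touches $f$ at $v$, and that $2\Lambda\ge d+5$ at this point. Let $\chi$ be the indicator of $\{y:\jb y\ge\jb v/8\}$. Then at $v$,
\[
Q(f,f)=Q_{1,1}+Q_{1,2}+Q_{1,3}+c_b\,\cN\jb v^\gamma g,
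\]
where
\[
Q_{1,1}=-\cL_f\big(\chi(g-f)\big)\le0,\qquad Q_{1,2}=\cL_f(\chi g),\qquad Q_{1,3}=\cL_f\big((1-\chi)f\big).
\]
The separate treatment of long jumps, and the order of integration in each term, follow \cite{ims}.

\subsection{Estimating $Q_{1,2}$}
For $\Lambda\ge2$ and $L>0$ let $P_\Lambda(y)=(1+y/\Lambda)^{-\Lambda}$ and
\[
J(\Lambda,L)=\int_{\{\zeta\in\R^{d-1}:\,|\zeta|\le L\}}\big(1-P_\Lambda(|\zeta|^2)\big)\,k(|\zeta|/L)\,\frac{d\zeta}{|\zeta|^{d-1+\nu}}\ \ge0 .
\]

\begin{lemma}\label{plane}
Let $\Lambda\ge2$, $\ell=\Lambda/\jb v^2$ and $\Omega\ge1$. Let $h\ge0$ be measurable and $C^2$ near $v$. Suppose that $h(y)\le h(v)(\jb v/\jb y)^{2\Lambda}$ for all $y$, and that $h(v+z)\le\Omega h(v)$ for $z\in D(v,w)$. Then
\[
I_wh(v)\le h(v)\Big(-\ell^{\nu/2}J\big(\Lambda,\sqrt\ell\,|v-w|\big)+C\,\Omega\,\ell^\nu\min\{|v|,|w|\}^\nu\Big).
\]
\end{lemma}
\begin{proof}
We may assume that $h(v)=1$. For $z\in D(v,w)$ put $\zeta=\sqrt\ell z$, $a=\sqrt\ell\min\{|v|,|w|\}$, and $y=2\ell\,v\cdot z=2\ell\,w\cdot z$. Then $|y|\le2a|\zeta|$ and
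\[
\frac{\jb{v\pm z}^2}{\jb v^2}=1+\frac{|\zeta|^2\pm y}\Lambda,\qquad\text{so}\qquad h(v\pm z)\le P_\Lambda(|\zeta|^2\pm y).
\]
On $[-1,\infty)$ we have $0\le P_\Lambda''\le\frac32(1-1/\Lambda)^{-\Lambda-2}\le24$. We use Taylor's formula when $2a|\zeta|\le1$, and the bound by $\Omega$ otherwise. In both cases
\[
\frac{h(v+z)+h(v-z)}2-1\le-\big(1-P_\Lambda(|\zeta|^2)\big)+48\,\Omega\min\{1,a^2|\zeta|^2\}.
\]
Now integrate in $z$, using $\int_{\R^{d-1}}\min\{1,a^2|\zeta|^2\}|\zeta|^{-(d-1)-\nu}d\zeta=Ca^\nu$.
\end{proof}

Let $\Omega:\R^d\to[1,\infty)$ be any measurable function such that $(\chi g)(v+z)\le\Omega(w)g(v)$ for $z\in D(v,w)$. By \eqref{g2}, one possible choice is
\begin{equation}\label{Om}
\Omega(w)=8^q\,e_n(\lambda\alpha|w|^p).
\end{equation}
Define
\begin{align*}
\cG&=\int f(w)\Big(\frac{|v-w|}{\jb v}\Big)^{\gamma+\nu}J\big(\Lambda,\sqrt\ell\,|v-w|\big)\,dw,\\
\cE&=\int f(w)\Big(\frac{|v-w|}{\jb v}\Big)^{\gamma+\nu}\Omega(w)\min\{|v|,|w|\}^\nu\,dw .
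\end{align*}
By \eqref{tan} and Lemma \ref{plane},
\begin{equation}\label{Q12}
Q_{1,2}\le\jb v^\gamma g(v)\,\Lambda^{\nu/2}\big(-\cG+C\ell^{\nu/2}\cE\big).
\end{equation}

Fix a structural $r_0\ge1$ such that $\int_{|w|\le r_0}f\ge m_0/2$. If $|w|\le r_0$ and $|v|\ge2r_0$, then $\frac13\le|v-w|/\jb v\le2$, and so $\sqrt\ell|v-w|\ge\frac13$. Since $P_\Lambda\le P_2$ on $[0,\infty)$, we have $J(\Lambda,L)\ge c$ for $L\ge\frac13$. Thus there is a structural $c_0>0$ with
\begin{equation}\label{Glow}
\cG\ge c_0\quad\text{for }|v|\ge2r_0 .
\end{equation}

\subsection{Estimating $Q_{1,3}$}
Suppose that $\jb{v+z}<\jb v/8$. Then $|v|>1$, $|v+z|\le|v|/8$ and $|z|\ge7|v|/8$. For $y$ in the domain of integration of \eqref{Kf}, the point $w=v+y$ satisfies $z\in D(v,w)$. So \eqref{g1} gives $|w|\ge\frac34\sqrt2\,|v|\ge|v|$, and hence $|y|\le2|w|$. By \eqref{tan},
\[
f(w)\le g(v)\big(\jb v/\jb w\big)^{d+5}\le Cg(v)\big(|v|/|y|\big)^{d+5}.
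\]
Inserting this in \eqref{Kf}, and using $\gamma+\nu<4$, gives $K_f(v,z)\le C\jb v^\gamma g(v)$. Therefore $Q_{1,3}\le CM_0\jb v^\gamma g(v)$. Altogether,
\begin{equation}\label{master}
\frac{Q(f,f)(v)}{\jb v^\gamma g(v)}\le\frac{Q_{1,1}}{\jb v^\gamma g(v)}+\Lambda^{\nu/2}\big(-\cG+C\ell^{\nu/2}\cE\big)+C+c_b\,\cN .
\end{equation}
The constant $C$ does not depend on the parameters of $g$. Combining \eqref{master}, \eqref{Glow} and Lemma \ref{conv} with $Y=1$, we obtain the following.

\begin{corollary}\label{large}
There are structural $\Lambda_*\ge(d+5)/2$ and $\varepsilon_*>0$ with the following property. If a barrier $g$ touches $f$ at $v$, and
\[
|v|\ge2r_0,\qquad\Lambda\ge\Lambda_*,\qquad\ell^{\nu/2}\cE\le\varepsilon_*,\qquad f\le\jb v^{-d}\ \text{on }B_v,
\]
then $Q(f,f)(v)\le-\frac{c_0}2\Lambda^{\nu/2}\jb v^\gamma g(v)$.
\end{corollary}

\subsection{A family of barriers that cannot be crossed}
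Fix $q=\max\{2\Lambda_*,\,d+6+4d/\nu\}$, which is structural, and let
\[
g_{R,n}(v)=\frac{NR^{-d-1}\,s^{-q}}{e_n(s^p)},\qquad s=\frac{\jb v}R .
\]

\begin{proposition}\label{key}
There are structural $N,R_*\ge1$ and $c_2>0$ such that the following holds for all $R\ge R_*$, $n\ge1$ and $p\in(0,2]$. If $g=g_{R,n}$ touches $f$ at $v$, then
\[
Q(f,f)(v)\le-c_2\,\Lambda^{\nu/2}\max\{R,\jb v\}^\gamma\,g(v).
\]
\end{proposition}
\begin{proof}
We choose $N$ in Case 1 and then $R_*\ge N$ in Case 2. The constants $c,C$ do not depend on $N$ or $R$. We have $q/2\le\Lambda\le q/2+s^p$. Moreover
\begin{equation}\label{tail}
f(w)\,e_n\big((\jb w/R)^p\big)\le CNR^{-d-1}\jb{w/R}^{-q}\quad\text{for }\jb w\ge R/2 .
\end{equation}

{\bf Case 1: $\jb v\le R$.} Here $\Lambda\le q$, and we may take $\Omega=8^qe$. Hence
\[
\Lambda^{\nu/2}\ell^{\nu/2}\cE\le C\int f(w)\big(|v-w|/\jb v\big)^{\gamma+\nu}dw .
\]
If $\gamma+\nu<0$, the last integral is at most $M_0+K_0$. If $\gamma+\nu\ge0$, we use $|v-w|\le2R\jb{w/R}$ and \eqref{tail} to bound it by $Cs^{-\gamma-\nu}(M_0+N/R)$. Since $R\ge N$, in both cases
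\[
\Lambda^{\nu/2}\ell^{\nu/2}\cE\le Cs^{-4}.
\]
Let $X=g(v)\jb v^{d+1}$. Then $X\ge e^{-1}Ns^{-(q-d-1)}$, and the choice of $q$ gives
\begin{equation}\label{X}
X^{\nu/d}\ge(N/e)^{\nu/d}s^{-4}.
\end{equation}
On $B_v$ we have $\chi=1$ and $|\nabla\log g|\le C/\jb v$. Apply Lemma \ref{coer} with $\mu=g(v)$. If $N$ is large, then $X\ge X_1$ and $g(v+z)\ge\frac34g(v)$ for $|z|\le r$. It follows that
\[
Q_{1,1}\le-\tfrac{c_1}4X^{\nu/d}\jb v^\gamma g(v).
\]
Also $f\le Cg(v)\le CX\jb v^{-d}$ on $B_v$, so Lemma \ref{conv} gives $c_b\,\cN\le\frac{c_1}8X^{\nu/d}+C$. By \eqref{master} and \eqref{X},
\[
\frac{Q(f,f)(v)}{\jb v^\gamma g(v)}\le-\frac{c_1}8X^{\nu/d}+Cs^{-4}\le-s^{-4}
\]
for a large structural $N$, which we now fix. Since $\jb v^\gamma s^{-4}\ge R^\gamma$ and $\Lambda\le q$, the claim follows.

{\bf Case 2: $\jb v>R$.} We verify the hypotheses of Corollary \ref{large}. We have $\Lambda\ge q/2\ge\Lambda_*$, and $|v|\ge2r_0$ if $R_*$ is large. On $B_v$,
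\[
f\le2^qNR^{-d-1}s^{-q}\le2^qNR^{-1}\jb v^{-d}\le\jb v^{-d},
\]
provided that $R_*\ge2^qN$.

Take $\Omega$ as in \eqref{Om}, so that $\Omega(w)\le8^qe_n((\jb w/R)^p)$. For $\jb w\le R/2$ we have $\Omega\le C$ and $\frac12\le|v-w|/\jb v\le2$. This region contributes at most $C(M_0+E_0)$ to $\cE$. By \eqref{tail} and $q-\nu\ge d+4$, the remaining region contributes at most
\[
CNR^{\nu-d-1}\int\jb{w/R}^{-d-4}\Big(\frac{|v-w|}{\jb v}\Big)^{\gamma+\nu}dw\le CNR^{\nu-1}.
\]
Here we used $\int\jb\xi^{-d-4}|\eta-\xi|^{\gamma+\nu}d\xi\le C\jb\eta^{\gamma+\nu}$, and $\jb v\le R\jb{v/R}\le2\jb v$. Finally, $\ell\le(q/2+s^2)/(Rs)^2\le q/R^2$. Thus
\[
\ell^{\nu/2}\cE\le C\big(R^{-\nu}+N/R\big)\le\varepsilon_*
\]
if $R_*$ is large.
\end{proof}

\subsection{Conclusion}\label{concl}
The proofs of (a) and (b) use the initial datum only through the following property: for all large $n$,
\begin{equation}\label{IC}
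\limsup_{t\downarrow0}\ \sup_{x,v}\ f(t,x,v)\,e_n(\alpha\jb v^p)\le C_0 .
\end{equation}
For a classical solution on $[0,T)$, this follows from \eqref{data}, continuity and rapid decay.

{\bf Step 1: propagation with some rate.} Let $0<p\le2$, $n\ge\lceil q/p\rceil$ and $R^{-p}\le\alpha/2$. Then
\[
e_{2n}(\alpha\jb v^p)=e_n(\tfrac\alpha2\jb v^p)^2\ge c'\jb v^q\,e_n\big((\jb v/R)^p\big),
\]
where $c'>0$ depends only on $\alpha,p,q$. Fix such an $R\ge R_*$ with $c'NR^{q-d-1}\ge2C_0$. It does not depend on $n$. For large $n$, \eqref{IC} gives $f<g_{R,n}$ at all small positive times. By Proposition \ref{key} and Lemma \ref{contact}, $f<g_{R,n}$ on $(0,T)$. Letting $n\to\infty$, we get
\[
f\le NR^{q-d-1}e^{-(\jb v/R)^p}.
\]
This proves (b).

{\bf Step 2: recovering the rate.} Let $p<2$. Suppose that $f\le C'e^{-\beta\jb v^p}$ on $(0,T)$, and let $0<\alpha_1\le\alpha$ satisfy $\lambda\alpha_1<\beta$. Consider the barrier $g=A/e_n(\alpha_1\jb v^p)$, with $\Omega(w)=e^{\lambda\alpha_1|w|^p}$. The product $f\Omega$ decays exponentially, so $\cE$ is bounded independently of $t,x,v,n$ and $A$. By \eqref{Lam},
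\begin{equation}\label{step2}
\ell\le\alpha_1\jb v^{p-2},\qquad\Lambda\ge\tfrac p4\min\{n,\alpha_1\jb v^p\}.
\end{equation}
Hence there is $V$, independent of $n$ and $A$, such that Corollary \ref{large} applies at every contact point with $\min\{|v|,n\}\ge V$.

Take $A=2C_0+C'e^{\alpha_1\jb V^p}$. Then there is no contact point with $|v|\le V$, and $f<g$ at small times by \eqref{IC}. Lemma \ref{contact} gives $f<g$ for all large $n$, so $f\le Ae^{-\alpha_1\jb v^p}$. Since $\lambda<1$, finitely many repetitions lead from the rate of Step 1 to the rate $\alpha$. This proves (a).

{\bf Step 3: generation.} Let $\gamma>0$ and $t_1>0$. Consider times $t<T$ with $t_1<t\le t_1+1$. Take $p=\rho$ and
\[
g=g_{R(t),n},\qquad R(t)=R_0(t-t_1)^{-1/\gamma},\qquad R_0\ge R_* .
\]
As $t\downarrow t_1$ we have $R\to\infty$, so $f<g$ for $t$ close to $t_1$. Next, $R\,\partial_R\log g=2\Lambda-d-1$ and $\Lambda\le q\max\{1,s\}^\rho$. Since $\rho(1-\nu/2)\le\gamma$,
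\[
-\partial_t\log g\le\frac{2\Lambda R^\gamma}{\gamma R_0^\gamma}\le\frac{2q}{\gamma R_0^\gamma}\,\Lambda^{\nu/2}\max\{R,\jb v\}^\gamma .
\]
Choose $R_0$ with $2q/(\gamma R_0^\gamma)<c_2$. Proposition \ref{key} and Lemma \ref{contact} give $f<g$. Letting $n\to\infty$,
\begin{equation}\label{gen1}
f(t,x,v)\le Ne^{-(\jb v/R(t))^\rho}\quad\text{for }\jb v\ge R(t).
\end{equation}

For the remaining velocities we repeat the argument of \cite{si}, with $g=A(t-t_1)^{-d/\nu}$. At a contact point, $X=g\jb v^{d+1}\ge A$ and $\cL_ff=-\cL_f(g-f)$. For $A$ large and structural, Lemmas \ref{coer} and \ref{conv} give
\[
Q(f,f)\le-\tfrac{c_1}4X^{\nu/d}\jb v^\gamma g\le-\tfrac{c_1}4g^{1+\nu/d}<-\tfrac d\nu A^{-\nu/d}g^{1+\nu/d}=\partial_tg .
\]
So $f\le A(t-t_1)^{-d/\nu}$. Given $t$, we use this bound for $\jb v\le R(t)$ and \eqref{gen1} otherwise, both with $t_1=t-\tau/2$. This proves (c). \qed

\section{Proof of Theorem \ref{thm2}}\label{sec6}

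By \eqref{S} and continuity in $\mathcal D'$, the map $t\mapsto f(t)$ is continuous from $(0,\infty)$ to $\mathcal S$. Then $Q(f,f)$ is continuous in $(t,v)$, and $f$ is a classical solution on $(0,\infty)$. It satisfies \eqref{H} by definition, so (c) holds. For (a) and (b) it remains to prove \eqref{IC}. We use an $L^1$ comparison argument in the spirit of \cite{gpv}.

{\bf Step 1: $f(t)\to f_0$ in $L^1$ as $t\to0$.} The convergence holds weakly in $L^1$, by the energy and entropy bounds. Let $H(F)=\int F\log F$. The Csisz\'ar--Kullback--Pinsker inequality and $H(f(t))\le H(f_0)$ give
\[
c\,\|f(t)-f_0\|_{L^1}^2\le H(f(t))+H(f_0)-2H\Big(\frac{f(t)+f_0}2\Big)\le2H(f_0)-2H\Big(\frac{f(t)+f_0}2\Big).
\]
The right side has nonpositive upper limit, because $H$ is weakly lower semicontinuous on sets of bounded mass and energy.

{\bf Step 2: a linear supersolution.} Fix $n\ge4\Lambda_*/p$ and let $g=C_0/e_n(\alpha\jb v^p)$, so that $f_0\le g$. We claim that $Q(f(t),g)\le\mu g$ for $t>0$, with a constant $\mu\ge0$ that may depend on $n$ and $f$.

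For large $|v|$ we have $\Lambda\ge\Lambda_*$. Apply Lemma \ref{plane} to $h=g$, with $\Omega(w)=e_n(\alpha|w|^p)$. As in \eqref{Q12},
\[
Q(f,g)\le\jb v^\gamma g\,\Big(\Lambda^{\nu/2}\big(-\cG+C\ell^{\nu/2}\cE\big)+c_b\,\cN\Big).
\]
Since $\Omega$ grows polynomially, $\cE$ is bounded uniformly in $t$ and $v$ by Theorem \ref{mom}. Also $\ell\le n\jb v^{-2}$. By \eqref{Glow} and the choice of $\Lambda_*$, $Q(f,g)\le0$ for large $|v|$. For bounded $v$ we have $|I_wg(v)|\le C\|g\|_{C^2}$, so $Q(f,g)$ is bounded. This proves the claim.

{\bf Step 3: comparison.} The function $h=f-e^{\mu t}g$ satisfies $\partial_th\le Q(f,h)$ for $t>0$. The set $\{h>0\}$ is bounded, locally uniformly in $t>0$. Let $Q_\varepsilon=Q_\varepsilon^+-Q_\varepsilon^-$ be the operator with kernel $b1_{\theta>\varepsilon}$, split into its gain and loss terms. Then
\[
\int_{\{h>0\}}Q_\varepsilon(f,h)\,dv\le\int\big(Q_\varepsilon^+(f,h_+)-Q_\varepsilon^-(f,h_+)\big)\,dv=0 .
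\]
By Lemma \ref{carl}, whose formula also holds for the truncated kernel, $Q_\varepsilon(f,h)\to Q(f,h)$ locally uniformly in $v$. Hence $\int h_+\,dv$ is nonincreasing on $(0,\infty)$. It is at most $\|f(t)-f_0\|_{L^1}$, so it vanishes by Step 1. Thus $f\le e^{\mu t}g$, which gives \eqref{IC}.

Steps 1 and 2 of Section \ref{concl} now apply, and their constants do not involve $\mu$. The last statement of the theorem follows from Theorem \ref{smooth}. \qed

\section{Proof of Theorem \ref{thm3}}\label{sec7}

In this section constants may depend on $f$. We have $\gamma+\rho\nu/2=\rho$, and $\jb v^\rho-|v|^\rho$ is bounded.

For $t>0$ and every unit ball $B$, the Gagliardo--Nirenberg inequality gives
\[
\|f(t)\|_{L^\infty(B)}\le C_j\|f(t)\|_{L^1(B)}^{j/(j+d)}\|f(t)\|_{C^j(\R^d)}^{d/(j+d)}\quad\text{for every }j\ge1 .
\]
So $f(t,v)\le C_ae^{-a|v|^\rho}$ for each $a<\fa(t)$. Conversely, such a bound implies $\fa(t)\ge a$. This proves \eqref{same}.

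Let $\Phi_t(a)=(a^{1-\nu/2}+(1-\nu/2)\kappa t)^{2/(2-\nu)}$, with $\Phi_t(\infty)=\infty$. The identity \eqref{law} says that $\fa(t)=\Phi_t(\fa(0))$. It follows from the three lemmas below, by letting $t_1\to0$ in the first.

\subsection{The lower bound for the rate}
\begin{lemma}
For $0<t_1<t_2$ we have $\fa(t_2)\ge\Phi_{t_2-t_1}(\fa(t_1))$.
\end{lemma}
\begin{proof}
By Theorem \ref{thm2}, $\fa(t_1)>0$. Let $0<a_1<\fa(t_1)$ and $0<\kappa'<\kappa$. Let $a(t)$ solve $a'=\kappa'a^{\nu/2}$ with $a(t_1)=a_1$. It suffices to show that the bound $f(t)\le Ce^{-a(t)\jb v^\rho}$, which holds at $t_1$, also holds at $t_2$ with a larger $C$. By subdividing the interval we may assume that $\lambda a(t_2)<a_1$. Theorem \ref{thm1}(a) gives $f\le C'e^{-a_1\jb v^\rho}$ on $[t_1,t_2]$.

Take $g=A/e_n(a(t)\jb v^\rho)$, and let $\min\{|v|,n\}\to\infty$. As in \eqref{step2} and the lines before it, $\cE$ stays bounded, $\ell\to0$ and $\Lambda\to\infty$, uniformly in $t$ and $A$. By dominated convergence, as $\Lambda,L\to\infty$,
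\[
J(\Lambda,L)\to J_\infty=k(0+)\int_{\R^{d-1}}\frac{1-e^{-|\zeta|^2}}{|\zeta|^{d-1+\nu}}\,d\zeta=2^{-\nu}b_0\,|\S^{d-2}|\,\frac{\Gamma(1-\nu/2)}\nu .
\]
Restricting the integral $\cG$ to $|w|^2\le|v|$ and using the energy bound, we get $\liminf\cG\ge mJ_\infty=\kappa(\rho/2)^{-\nu/2}$, uniformly in $t$. By \eqref{master}, there is $V$ such that
\[
Q(f,f)(v)<-\kappa'(\rho/2)^{-\nu/2}\Lambda^{\nu/2}\jb v^\gamma g(v)
\]
at all contact points with $\min\{|v|,n\}\ge V$. On the other hand, $\Lambda\le\frac\rho2a\jb v^\rho$, so
\[
-\partial_t\log g=\frac{2a'}{\rho a}\,\Lambda\le\kappa'(\rho/2)^{-\nu/2}\Lambda^{\nu/2}\jb v^\gamma .
\]
Choose $A$, independently of $n$, so large that $f<g$ at $t_1$ and for $|v|\le V$. Apply Lemma \ref{contact} and let $n\to\infty$.
\end{proof}

\subsection{The rate near the initial time}
Write $\sigma=\cos\theta\,u/|u|+\sin\theta\,\omega$, where $\omega$ is a unit vector orthogonal to $u$. A bar denotes the average over $\omega$. We have
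\begin{align}
v'-v&=-\sin^2(\theta/2)\,u+\tfrac12\sin\theta\,|u|\,\omega,\label{vp}\\
|v'|^2-|v|^2&=-\sin^2(\theta/2)\,(|v|^2-|v_*|^2)+\sin\theta\,|u|\,\omega\cdot v_* .\label{vp2}
\end{align}
Let $W$ be smooth, with polynomially bounded derivatives. For $t>0$,
\begin{gather*}
\frac d{dt}\int fW\,dv=\iint f(v)f(v_*)\,\cA W(v,v_*)\,dv\,dv_*,\\
\cA W(v,v_*)=|u|^\gamma\int_{\S^{d-1}}\big(\overline{W(v')}-W(v)\big)\,b\,d\sigma .
\end{gather*}
By \eqref{vp} and Taylor's formula,
\begin{equation}\label{tay}
\big|\overline{W(v')}-W(v)\big|\le C\theta^2\sup_y\big(|u||\nabla W(y)|+|u|^2|D^2W(y)|\big),
\end{equation}
where $y$ ranges over the segments $[v,v']$. We also use the increasing function
\[
\Theta(Y)=\int_{\S^{d-1}}\big(1-e^{-Y\theta^2/8}\big)\,b\,d\sigma .
\]
By \eqref{b}, \eqref{b0} and rescaling in $\theta$,
\begin{equation}\label{Th}
\Theta(Y)\le CY^{\nu/2}\ \text{ for all }Y\ge0,\qquad\Theta(Y)\sim\frac\kappa m\Big(\frac Y\rho\Big)^{\nu/2}\ \text{ as }Y\to\infty .
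\end{equation}

\begin{lemma}
We have $\liminf_{t\downarrow0}\fa(t)\ge\fa(0)$.
\end{lemma}
\begin{proof}
Let $0<\alpha<\fa(0)$ and $W=\jb v^je_n(\alpha\jb v^\rho)$, where $j>16/(2-\rho)$ will be chosen large. Then $1/W$ is a barrier, so $W=e^{\phi(E)}$ with $j/2\le\Lambda\le(j+\alpha)\jb v^\rho$. Since $|\phi''|\le\phi'/E$,
\begin{equation}\label{DW}
|\nabla W|\le2\Lambda W/\jb v,\qquad|D^2W|\le10\Lambda^2W/\jb v^2 .
\end{equation}
We claim the following Povzner type inequality, with $C$ independent of $n$:
\begin{equation}\label{pov}
G:=\cA W(v,v_*)+\cA W(v_*,v)\le C\,W(v)W(v_*).
\end{equation}
By symmetry, assume that $|v_*|\le|v|$.

Every point $y$ of $[v,v']$ or $[v_*,v_*']$ satisfies $|y|^2\le|v|^2+|v_*|^2$. Hence $W(y)\le2^{j/2}\jb{v_*}^{-j}W(v)W(v_*)$ and $\Lambda(y)\le C\jb v^2$. By \eqref{tay} and \eqref{DW},
\[
G\le C\jb v^8\jb{v_*}^{-j}\,W(v)W(v_*).
\]
This proves \eqref{pov} when $v$ is bounded or $\jb{v_*}\ge\jb v^{8/j}$.

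Now let $|v|$ be large and $\jb{v_*}<\jb v^{8/j}$. Then $|v_*|\le|v|/100$ and $\ell|v_*|^2\le1/100$, where $\ell=\ell(v)$. Concavity of $\phi$ gives $W(v')\le W(v)e^{\ell(|v'|^2-|v|^2)}$. We use \eqref{vp2}, the symmetry $\omega\to-\omega$, and the inequalities $\cosh y\le e^{y^2/2}$ and $\sin^2(\theta/2)\ge\theta^2/5$. They yield
\[
\frac{\overline{W(v')}}{W(v)}\le\exp\Big(-\tfrac15\ell\theta^2(|v|^2-|v_*|^2)+\tfrac12\ell^2\theta^2|u|^2|v_*|^2\Big)\le e^{-\Lambda\theta^2/8}.
\]
So $\cA W(v,v_*)\le-\Theta(j/2)|u|^\gamma W(v)$.

Points $y\in[v_*,v_*']$ satisfy $|y|\le|v_*|+|u|/\sqrt2$, and hence $\jb y\le\frac34\jb v$. By \eqref{tan}, $W(y)\le W(v)(\jb y/\jb v)^{2\Lambda(y)}$. Together with \eqref{tay} and \eqref{DW}, this gives
\[
\cA W(v_*,v)\le C''\,|u|^\gamma W(v)\,\sup_{\Lambda\ge1}\Lambda^2(3/4)^{2\Lambda-2},
\]
where $C''$ depends only on $d$ and $b$. Since $\Theta(j/2)\to\infty$, we get $G\le0$ once $j$ is large. This proves \eqref{pov}.

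Thus $Y(t)=\int f(t)W$ satisfies $Y'\le CY^2$ for $t>0$. By Theorem \ref{mom} and the weak continuity of $f$,
\[
Y(0+)=\int f_0W\le Y_0:=\int f_0\jb v^je^{\alpha\jb v^\rho}<\infty .
\]
Hence $Y(t)\le2Y_0$ for $t\le1/(2CY_0)$. Letting $n\to\infty$ gives $\fa(t)\ge\alpha$ for these $t$.
\end{proof}

\subsection{The upper bound for the rate}
\begin{lemma}
For $t>0$ we have $\fa(t)\le\Phi_t(\fa(0))$.
\end{lemma}
\begin{proof}
It suffices to show that $\fa(0)\ge a$ whenever $a>0$ and $\beta:=\Phi_t(a)<\fa(t)$.

{\bf Step 1: the test function.} Let $\mu=2\gamma/\nu$. Let $0\le\chi_\varepsilon\le1$ be smooth, compactly supported in $(0,1)$, and equal to $1$ on $[\varepsilon,1-\varepsilon]$. Put
\[
\psi(r)=-a\rho\int_r^\infty\chi_\varepsilon(s)\,s^{-\mu-1}ds .
\]
Then $\psi$ is nondecreasing, is constant near $0$, vanishes on $[1,\infty)$, and satisfies
\begin{equation}\label{psi1}
r^\gamma\big(r\psi'(r)/\rho\big)^{\nu/2}\le a^{\nu/2}.
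\end{equation}
As $\varepsilon\to0$, the quantity $S_\varepsilon=\sup_{r\ge0}(\psi(r)-\beta r^\rho)$ tends to
\begin{equation}\label{psi2}
\sup_{0<r\le1}\Big(\frac{a\rho}\mu(1-r^{-\mu})-\beta r^\rho\Big)=\frac{\nu a-2a^{\nu/2}\beta^{1-\nu/2}}{2-\nu}=-a-\kappa ta^{\nu/2}.
\end{equation}
Indeed, the supremum is attained where $r^{\rho+\mu}=a/\beta$, and $\rho/(\rho+\mu)=\nu/2$.

Fix $\varepsilon$. Set $\Psi(\xi)=\psi(|\xi|)$ and $W(v)=\exp(R^\rho\Psi(v/R))$.

{\bf Step 2: a lower bound for $\cA W$.} We claim that, as $R\to\infty$,
\begin{equation}\label{low}
\int f(v_*)\,\cA W(v,v_*)\,dv_*\ge-\big(\kappa a^{\nu/2}+o(1)\big)R^\rho\,W(v),
\end{equation}
uniformly in $v$ and in time. Write $\xi=v/R$, $\xi_*=v_*/R$, $\xi'=v'/R$, $\eta=\xi-\xi_*$ and $r=|\xi|$.

If $r\ge3(1+|\xi_*|)$, then $|\xi'|\ge|\eta|/\sqrt2-|\xi_*|\ge1$, so $\cA W=0$. Assume therefore that $r<3(1+|\xi_*|)$. By Jensen's inequality,
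\[
\overline{W(v')}\ge W(v)\,e^{R^\rho\Delta},\qquad\Delta:=\overline{\Psi(\xi')}-\Psi(\xi).
\]
Fix $\delta\in(0,1)$.

If $|\xi_*|>\delta$, then $|\eta|\le C_\delta|\xi_*|$, and \eqref{tay} gives $\Delta\ge-C_\delta\theta^2|\xi_*|^2$. By \eqref{Th} and $\gamma+\nu<2$,
\[
\cA W\ge-C_\delta R^\rho|\xi_*|^{\gamma+\nu}W(v)\ge-C_\delta R^{\rho-2}|v_*|^2\,W(v).
\]
By conservation of energy, the contribution of these $v_*$ to \eqref{low} is at least $-o(R^\rho)W(v)$.

If $|\xi_*|\le\delta$, then $r\le6$. By \eqref{vp},
\[
\Delta=\theta^2\Big(-\frac14\,\eta\cdot\nabla\Psi(\xi)+\frac{|\eta|^2\operatorname{tr}D^2\Psi(\xi)-D^2\Psi(\xi)\eta\cdot\eta}{8(d-1)}\Big)+O(\theta^3).
\]
For $\eta=\xi$ the bracket equals $-r\psi'(r)/8$. Hence $\Delta\ge-\frac{\theta^2}8(r\psi'(r)+C\delta)$ for $\theta\le\delta$. For $\theta>\delta$ we use only $W(v')\ge0$. This gives
\[
\cA W\ge-R^\gamma\Big((r+\delta)^\gamma\,\Theta\big(R^\rho(r\psi'(r)+C\delta)\big)+C_\delta\Big)W(v).
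\]
Now use \eqref{Th} and \eqref{psi1}, and integrate in $v_*$. Letting first $R\to\infty$ and then $\delta\to0$ proves \eqref{low}.

{\bf Step 3: conclusion.} The function $W-1$ has compact support, so $\int fW$ is continuous at time $0$. By \eqref{low} and Gronwall's lemma,
\begin{align*}
\int_{|v|\ge R}f_0\le\int f_0W&\le e^{(\kappa a^{\nu/2}+o(1))tR^\rho}\int f(t)W\\
&\le e^{(\kappa ta^{\nu/2}+S_\varepsilon+o(1))R^\rho}\int f(t)\,e^{\beta|v|^\rho}.
\end{align*}
The last integral is finite. Let $R\to\infty$ and then $\varepsilon\to0$. By \eqref{psi2},
\[
\limsup_{R\to\infty}R^{-\rho}\log\int_{|v|\ge R}f_0\le-a .
\]
This implies $\fa(0)\ge a$.
\end{proof}

\appendix
\section{Proofs of the lemmas from Section 4.2}

The bounds \eqref{H} imply $\int f\log(1+f)\le C$, so $f$ is uniformly integrable, with a structural modulus. They also give structural constants $l,r_1,s_0>0$ such that $S_0=\{|w|\le r_1:f(w)\ge l\}$ has measure at least $s_0$; see \cite[Lemma 4.6]{si}.

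\begin{proof}[Proof of Lemma \ref{coer}]
Let $S=\{w\in S_0:|w-v|\ge\eta\jb v\}$, with $\eta\le\frac12$. If $\jb v\ge2\jb{r_1}$, then $S=S_0$. Otherwise the removed ball has radius at most $2\eta\jb{r_1}$. So $|S|\ge s_0/2$ for a small structural $\eta$. On $S$, $|w-v|$ is comparable to $\jb v$.

Let $\Pi(z)$ be the $(d-1)$-dimensional measure of $S\cap(v+z^\perp)$. Then $\Pi\le C$. For $|z|\le r\le\eta\jb v$, formula \eqref{Kf} gives
\[
K_f(v,z)\ge c\,r^{-d-\nu}\jb v^{1+\gamma+\nu}\,\Pi(z).
\]
By \eqref{fub},
\[
\int_{|z|\le r}\Pi(z)\,dz=c\,r^d\int_S\frac{dw}{|w-v|}\ge\frac{c\,r^d}{\jb v}.
\]
Let $Z=\{|z|\le r:f(v+z)>\mu/2\}$. Since $\jb{v+z}\ge\jb v/2$ on $Z$, Chebyshev's inequality gives
\[
|Z|\le\frac{8(M_0+E_0)}{\mu\jb v^2}=\frac C{C_1^d}\,\frac{r^d}{\jb v}.
\]
Choose $C_1$ so large that $Z$ carries at most half of the above lower bound for $\int\Pi$. Then choose $X_1$ so that $C_1X_1^{-1/d}\le\eta$. The integral in the lemma is at least $c\,r^{-\nu}\jb v^{\gamma+\nu}=c_1\jb v^\gamma X^{\nu/d}$.
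\end{proof}

\begin{proof}[Proof of Lemma \ref{conv}]
For $\gamma\ge0$ use the mass and energy bounds, and for $\gamma<-\nu$ use \eqref{K0}. Let $-\nu\le\gamma<0$ and $0<\delta\le\frac12$. Let $M_\delta$ be the mass of $f$ in the ball $\{|w-v|\le\delta\jb v\}$. Given this mass and the bound $f\le Y\jb v^{-d}$, the integral of $f(w)|v-w|^\gamma$ over the ball is largest when the mass is packed around $v$. Hence
\[
\cN(v)\le M_0\,\delta^\gamma+CM_\delta^{1+\gamma/d}\,Y^{-\gamma/d},
\]
and $Y^{-\gamma/d}\le Y^{\nu/d}$. If $\jb v\ge\delta^{-1/2}$, then $M_\delta\le4(M_0+E_0)\delta$. Otherwise the ball has radius at most $\delta^{1/2}$, and uniform integrability applies. So $M_\delta\to0$ as $\delta\to0$, uniformly in $v$ and $f$. It remains to choose $\delta$ small.
\end{proof}

\end{document}
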